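\documentclass[11pt]{amsart}

\usepackage[text={400pt,660pt},centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\si}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\cut}{cut}
\newcommand{\MinBis}{\mathsf{MinBis}}
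\newcommand{\MaxCut}{\mathsf{MaxCut}}
\newcommand{\SG}{\mathsf{SG}}

\begin{document}

\title[Minimum bisection and maximum cut are not complementary]{Minimum bisection and maximum cut \\ of a random regular graph are not complementary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zdeborov\'a and Boettcher conjectured that the minimum bisection and the maximum cut of a random regular graph add up asymptotically to the number of edges, both being determined by the ground state of a spin glass. Parisi's formula confirms this to leading order in the degree. We prove that the conjecture is false for every sufficiently large even degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $d \ge 3$ be an integer and, for every even $N > d$, let $G_N$ be drawn uniformly among the $d$-regular graphs on $\{1,\ldots,N\}$. For $\si \in \{-1,1\}^N$, we write $\cut(\si)$ for the number of edges $\{v,v'\}$ such that $\si_v \neq \si_{v'}$. The minimum bisection and the maximum cut of $G_N$ are
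\begin{equation*}
\MinBis_N := \min\Big\{ \cut(\si) \ : \ \sum_{v = 1}^N \si_v = 0 \Big\}, \qquad \MaxCut_N := \max_\si \, \cut(\si).
\end{equation*}
Thus $\MinBis_N$ is the ground-state energy of the ferromagnet at zero magnetization, and $dN/2 - \MaxCut_N$ is that of the antiferromagnet. Between these two models lies the spin glass. To define it, we put independent uniform signs $J_{vv'}$ on the edges, and set
\begin{equation*}
\SG_N := \min_\si \, \# \big\{ \text{edges } \{v,v'\} \ : \ J_{vv'} \si_v \si_{v'} = -1 \big\}.
\end{equation*}
On a tree, the signs of the couplings can be removed by a change of variables. As a result, the cavity equations of the three models have the same solutions, as long as one only considers solutions that are invariant under the reversal of all spins. On the basis of this observation and of numerical simulations, Zdeborov\'a and Boettcher~\cite{ZB} conjectured that the three ground-state energies agree up to $o(N)$, and in particular that
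\begin{equation}
\label{e.ZB}
\MinBis_N + \MaxCut_N = \frac{dN}{2} + o(N).
\end{equation}
Dembo, Montanari and Sen \cite{DMS} proved this to leading order in $d$, confirming a prediction that goes back to \cite{FA}. They showed that in the limit of large $N$, the ratios $\MinBis_N/N$ and $\MaxCut_N/N$ are
\begin{equation*}
\frac d 4 - \mathsf P_* \sqrt{\frac d 4} + o(\sqrt d) \qquad \text{and} \qquad \frac d 4 + \mathsf P_* \sqrt{\frac d 4} + o(\sqrt d)
\end{equation*}
respectively, where $\mathsf P_*$ is the ground-state energy of the Sherrington-Kirkpatrick model, as given by Parisi's formula.

\smallskip

Our purpose is to show that \eqref{e.ZB} is nonetheless false.

\begin{theorem}[Failure of the Zdeborov\'a-Boettcher conjecture]
\label{t.main}
There exists $d_0 < \infty$ such that, for every even $d \ge d_0$, we have
\begin{equation*}
\MinBis_N + \MaxCut_N \le \frac{dN}{2} - 9^{-d} N \qquad \text{and} \qquad \MinBis_N \le \SG_N - 9^{-d} N,
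\end{equation*}
with probability tending to $1$ as $N$ tends to infinity.
\end{theorem}

At inverse temperature $\beta$, the free energy is within $\beta^{-1} N \log 2$ of the ground-state energy. The free energy of the ferromagnet at zero magnetization therefore also differs from those of the two other models as soon as $\beta \ge 9^d$.

\smallskip

Minimum bisection is a basic example of a disordered mean-field model that is not convex, in the sense that the interpolation method of \cite{GT,FL,PT,BGT} does not apply to it; see \cite[Section~4]{Gam}. For fully connected models, it was proposed in~\cite{Mou} to enrich the system with a measure-valued parameter, and to characterize the limit free energy, as a function of this parameter, by a Hamilton-Jacobi equation. This has recently led to the identification of the free energy of non-convex models \cite{CIM,BM,CHI}. For diluted models, the M\'ezard-Parisi formula has been proved under the positivity conditions of \cite{PT}, see \cite{OAI,Pan}, and these conditions exclude minimum bisection. The conjecture of \cite{ZB} would have reduced this problem to a convex one. Theorem~\ref{t.main} shows that the lack of convexity changes the answer.

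\smallskip

We borrow from \cite{Mou} the idea of studying the energy as a function on a space of measures. Here the measure describes the vertices of the graph, and we only seek inequalities between different values of this function. They derive from an interpolation lemma that is essentially that of Bayati, Gamarnik and Tetali \cite{BGT}, in the form given to it by Salez \cite{Sal}. The inequalities in Theorem~\ref{t.main} with $-9^{-d}N$ replaced by $o(N)$ are routine consequences of this lemma, and what is new is their strictness. To obtain it, we also apply the lemma \emph{inside the vertices}, by cutting them in halves and reassembling the halves in a different way. This is a form of reflection positivity, in a spirit similar to \cite{FLS}. Together with the harmonic analysis of semigroups \cite{LM,BCR}, it reduces the comparison of two random graph models to an inequality between two explicit polynomials.

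\smallskip

The reason for the failure of \eqref{e.ZB} is simple to describe. In a ground state, a positive proportion of the vertices have exactly half of their edges violated, and the spins at these vertices can be reversed at no cost. A ferromagnet gains energy by becoming magnetized. One can thus try to give a small magnetization to the other spins, and let the free spins restore the balance. The difficulty is that our lower bound on the proportion of free spins is exponentially small in $d$. We must therefore show that an exponentially small magnetization is still profitable, which is far beyond the accuracy of a comparison with Parisi's formula. We do so by a renormalization argument. For a suitable model, if $g(m)$ denotes the energy gained over the spin glass when a magnetization of at most $m$ is allowed, then up to a negligible error,
\begin{equation*}
g(m/2) \ge g(m)/4.
\end{equation*}
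Since it is easy to see that $g(1) > 0$, the gain persists at small scales.

\smallskip

The constant $d_0$ that comes out of the proof is very large, and the parity of $d$ is used in an essential way. In particular, we prove nothing about the small degrees that were simulated in \cite{ZB}.

\smallskip

Section~\ref{s.model} introduces the enriched model and the interpolation inequalities. These are turned into a comparison principle in Section~\ref{s.comp}. The renormalization argument occupies Section~\ref{s.descent}, and Section~\ref{s.proof} completes the proof of Theorem~\ref{t.main}. Section~\ref{s.heur} contains some heuristic comments.

\section{The enriched model}
\label{s.model}

We embed the three problems into a family of models indexed by a number $p \in [-1,1]$ and a measure $\nu$. From now on, $d$ is even.

\smallskip

A \emph{type} is an element $\tau = (a,b,w)$ of the additive semigroup $\cT := \N \times \N \times \Z$, where $0 \in \N$. Its \emph{degree} is $a+b$, its \emph{weight} is $w$, and its \emph{mirror image} is $\tau^* := (b,a,-w)$. All measures on $\cT$ are real and have finite support, and $\cM$ denotes the set of non-negative ones. We write $*$ for the convolution, $\nu^*$ for the image of $\nu$ under $\tau \mapsto \tau^*$, and
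\begin{equation*}
\deg \nu := \sum_{\tau = (a,b,w)} (a+b) \, \nu(\tau), \qquad \|\nu\| := \sum_{\tau = (a,b,w)} (1+a+b+|w|) \, |\nu(\tau)|.
\end{equation*}

Consider a finite set $V$ of vertices with types $(a_v,b_v,w_v)_{v \in V}$. We attach to $v$ a number $a_v$ of half-edges with sign $+1$, and a number $b_v$ with sign $-1$. If $h$ is a half-edge at $v$ with sign $\ep_h$, and $\si \in \{-1,1\}^V$, we set $\si(h) := \ep_h \si_v$. We match the half-edges uniformly at random, leaving one out if their number is odd, and give to each edge $\{h,h'\}$ an independent sign $J_{hh'}$ of mean $p$. The edge is \emph{violated} by $\si$ if $J_{hh'} \si(h) \si(h') = -1$, and the energy of $\si$ is
\begin{equation}
\label{e.def.H}
H(\si) := \#\{\text{edges violated by } \si\} + d \, \Big| \sum_{v \in V} w_v \si_v \Big|.
\end{equation}
For $\nu \in \cM$ and a real number $N > 0$, we take $\lfloor N \nu(\tau) \rfloor$ vertices of each type $\tau$, and define
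\begin{equation*}
f(p,\nu) := \limsup_{N \to \infty} \frac 1 N \, \E \min_\si H(\si).
\end{equation*}

If all vertices have type $(d,0,1)$, their number is even and $p = 1$, then $\min H$ is the minimum bisection of the configuration model. Indeed, reversing a spin of the majority violates at most $d$ new edges, and reduces the last term in \eqref{e.def.H} by $2d$. The ferromagnet at zero magnetization, the spin glass and the antiferromagnet thus correspond respectively to
\begin{equation*}
f(1,\de_{(d,0,1)}), \qquad f_0 := f(0,\de_{(d,0,0)}), \qquad \text{and} \qquad f(-1,\de_{(d,0,0)}).
\end{equation*}
We denote by $\pi_0$ the law of the type of a vertex of degree $d$ and weight $0$ whose half-edges have independent uniform signs. Then $f(p,\pi_0) = f_0$ for every $p$.

\begin{lemma}[Elementary properties]
\label{l.basic}
The quantity $f(p,\nu)$ depends on $\nu$ only through $\nu + \nu^*$. For every $\lambda > 0$ and $\nu,\nu' \in \cM$, we have $f(p,\lambda \nu) = \lambda f(p,\nu)$ and
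\begin{equation}
\label{e.lip}
|f(p,\nu) - f(p,\nu')| \le d \, \|\nu - \nu'\|.
\end{equation}
\end{lemma}

\begin{proof}
Replacing the type of $v$ by its mirror image and $\si_v$ by $-\si_v$ does not change the energy. Homogeneity is clear. A uniform matching of $n+1$ half-edges can be obtained from a uniform matching of $n$ half-edges by deleting at most one edge and creating at most one. Adding a vertex of type $(a,b,w)$ therefore changes $\E \min H$ by at most $a+b+d|w|$, which gives \eqref{e.lip}.
\end{proof}

The following remarks will be used freely. First, by the last estimate in this proof, the number of vertices of type $\tau$ may be random, provided that it is within $o(N)$ of $N\nu(\tau)$ in $L^1$. In particular, types may be sampled independently. Second, let us say that a sign is \emph{scrambled} when it is replaced by an independent uniform sign. For $q \in [0,1]$, scrambling each edge with probability $1-q$ changes $p$ into $pq$. Scrambling a uniformly chosen set that contains a proportion $1-q+o(1)$ of the edges has the same effect on $\E \min H$, up to $o(N)$. Third, when the degrees are fixed, changing one sign or one weight, or exchanging the endpoints of two edges, modifies $\min H$ by $O(1)$. By Azuma's inequality, see \cite[Theorem~2.19]{Wor}, we have
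\begin{equation}
\label{e.concentration}
N^{-1} \left( \min H - \E \min H \right) \xrightarrow[N \to \infty]{} 0 \quad \text{in probability}.
\end{equation}

\begin{proposition}[Interpolation inequalities]
\label{p.interp}
Let $\nu \in \cM$ and $p \in [-1,1]$.

\smallskip

(1) The function $f(\cdot,\nu)$ is non-increasing on $[-1,1]$.

\smallskip

(2) If $\deg \nu = d$, then
\begin{equation}
\label{e.dilute}
f\big(p, \tfrac 1 4 \nu + \tfrac 3 4 \pi_0\big) \le \tfrac 1 4 f\big(\tfrac p 4, \nu\big) + \tfrac 3 4 f_0.
\end{equation}

(3) For every $\lambda > 0$ and all probability measures $\alpha_1, \alpha_2 \in \cM$,
\begin{equation}
\label{e.vertex}
f(p, \nu + 2 \lambda \, \alpha_1 * \alpha_2^*) \le f(p, \nu + \lambda \, \alpha_1 * \alpha_1^* + \lambda \, \alpha_2 * \alpha_2^*).
\end{equation}
\end{proposition}

All three parts follow from the next lemma, whose proof follows \cite{Sal}. The point to retain is that the function $H_0$ is arbitrary.

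\begin{lemma}[Rematching]
\label{l.rematch}
Let $\Sigma$ be a finite set, $H_0 : \Sigma \to \R$ and $L > 0$. Let $I_1, I_2$ be disjoint sets with $2n$ elements each, and for every $i \in I_1 \cup I_2$, let $\ell_i : \Sigma \to \{-1,1\}$. For every partial matching $M$ of $I_1 \cup I_2$, set
\begin{equation}
\label{e.def.Phi}
\Phi(M) := \min_{\si \in \Sigma} \Big( H_0(\si) + L \sum_{\{i,j\} \in M} \1_{\{\ell_i(\si) = \ell_j(\si)\}} \Big).
\end{equation}
Let $M_\times$ be a uniform perfect matching between $I_1$ and $I_2$, and let $M_\parallel$ be the union of independent uniform perfect matchings of $I_1$ and of $I_2$. For some absolute constant~$C$,
\begin{equation*}
\E \, \Phi(M_\times) \le \E \, \Phi(M_\parallel) + C L n^{2/3}.
\end{equation*}
\end{lemma}

\begin{proof}
Fix $M$, and let $S_u \subseteq \Sigma$ be the set on which the function minimized in \eqref{e.def.Phi} is at most $\Phi(M) + u$. Adding the pair $\{i,j\}$ to $M$ increases $\Phi$ by
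\begin{equation*}
\Delta(i,j) := \int_0^L \1_{\{\ell_i = \ell_j \text{ on } S_u\}} \, \mathrm{d} u \in [0,L].
\end{equation*}
The integrand is the indicator of an equivalence relation, so the matrix $\Delta$ is positive semidefinite. Let $\phi(n_1,n_2,n_3)$ be the average of $\Phi$ over the matchings with $n_1$ pairs inside $I_1$, $n_2$ pairs inside $I_2$, and $n_3$ pairs across. Suppose that these matchings leave at least $r \ge 2$ elements unmatched on each side. We test $\Delta$ against the difference of the uniform measures on the two sets of unmatched elements. After removing the diagonal terms and averaging over $M$, we get
\begin{equation}
\label{e.one.step}
\phi(n_1,n_2,n_3+1) \le \tfrac 1 2 \phi(n_1+1,n_2,n_3) + \tfrac 1 2 \phi(n_1,n_2+1,n_3) + L/r.
\end{equation}

We may assume that $n$ is large. Set $r := \lceil n^{2/3} \rceil$ and $T := 2n-2r$. Let $(X_j,Y_j)$ be the walk started at $(0,0)$ that increases a uniformly chosen coordinate by $1$ at each step, and let $\theta$ be the first time $j$ such that $j = T$ or $|X_j - Y_j| = r$. For $j < \theta$, a matching with parameters $(X_j,Y_j,T-j-1)$ leaves $2r+1 \mp (X_j-Y_j) \ge r$ elements unmatched on the two sides. Summing \eqref{e.one.step} up to time $\theta$ gives
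\begin{equation*}
\phi(0,0,T) \le \E \, \phi(X_\theta,Y_\theta,T-\theta) + TL/r.
\end{equation*}
The left side is at least $\phi(0,0,2n) - 2rL$. If $\theta = T$, then $X_\theta, Y_\theta \le n$, so that $\phi(X_\theta,Y_\theta,0) \le \phi(n,n,0)$. By Kolmogorov's inequality, the event $\theta < T$ has probability at most $T/r^2$, and on this event we use that $\phi \le \phi(n,n,0) + 2nL$. All the errors are $O(Ln^{2/3})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.interp}]
Each step treats one part. We discard $O(1)$ edges whenever parity requires it.

\smallskip

\emph{Step 1.} Let $p < p'$. We can couple the two models so that they differ only on a set of edges, containing each edge independently with probability $(p'-p)/2$, on which the signs are $-1$ in the first model and $+1$ in the second. We condition on all the other edges and their signs, and call $H_0$ the energy \eqref{e.def.H} computed with those edges only. The remaining half-edges are matched uniformly. We split them uniformly at random into two sets $I_1,I_2$ of equal size, and apply Lemma~\ref{l.rematch} with $L = 1$, $\ell_h(\si) = \si(h)$ for $h \in I_1$, and $\ell_h(\si) = -\si(h)$ for $h \in I_2$. After averaging over the splitting, both $M_\times$ and $M_\parallel$ are uniform matchings of $I_1 \cup I_2$. The pairs of $M_\times$ act as edges of sign $+1$, and those of $M_\parallel$ as edges of sign $-1$. Hence $f(p',\nu) \le f(p,\nu)$.

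\smallskip

\emph{Step 2.} In the model on the left side of \eqref{e.dilute}, let $V_1$ and $V_2$ be the sets of vertices that come from $\frac 1 4 \nu$ and $\frac 3 4 \pi_0$. The half-edges at $V_2$ have independent uniform signs, so we may instead give them the sign $+1$ and scramble every edge that meets $V_2$. A quarter of the half-edges belong to $V_1$. Up to $o(N)$, there are thus $dN/32$ edges inside~$V_1$, and $3dN/16$ edges between $V_1$ and $V_2$. We condition on the edges inside $V_1$ and inside $V_2$ and on their signs, call $H_0$ the energy computed with these edges only, and let $I_1,I_2$ be the sets of remaining half-edges at $V_1,V_2$. We apply Lemma~\ref{l.rematch} with $L = 1$ and $\ell_h(\si) = \eta_h \si(h)$, where $(\eta_h)$ are independent uniform signs. Every pair then acts as a scrambled edge.

With $M_\times$, we recover the original model. With $M_\parallel$, no edge joins $V_1$ to $V_2$, and since the weights vanish on $V_2$, the minimum splits into a sum of two terms. By permutation invariance, the half-edges at $V_1$ are matched uniformly among themselves, and the scrambled edges form a uniformly chosen subset, which contains $3dN/32 + o(N)$ of these $dN/8 + o(N)$ edges. This is the model with parameters $(\frac p 4,\frac 1 4\nu)$. On $V_2$, we see the spin glass with $3N/4$ vertices. This proves \eqref{e.dilute}.

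\smallskip

\emph{Step 3.} Let $n := \lfloor \lambda N \rfloor$. To the vertices prescribed by $\nu$, we add two sets $I_1,I_2$ of $2n$ vertices each, with independent types $(\tau_i)$ of law $\alpha_1$ on $I_1$ and $\alpha_2$ on $I_2$. We sample the edges and their signs, and let $H_0$ be the resulting energy. We apply Lemma~\ref{l.rematch} with $\ell_i(\si) = \si_i$, and with a constant $L$ larger than $a+b+2d|w|$ for every $(a,b,w)$ in the supports of $\alpha_1$ and $\alpha_2$. Reversing a spin in $I_1 \cup I_2$ changes $H_0$ by less than $L$, so every minimizer in \eqref{e.def.Phi} satisfies $\si_j = -\si_i$ for all $\{i,j\} \in M$. Each pair $\{i,j\}$ thus behaves exactly as a single vertex of type $\tau_i + \tau_j^*$. The matching $M_\times$ produces $2n$ vertices with independent types of law $\alpha_1 * \alpha_2^*$, while $M_\parallel$ produces $n$ of law $\alpha_1 * \alpha_1^*$ and $n$ of law $\alpha_2 * \alpha_2^*$. In both cases the half-edges are matched uniformly, and \eqref{e.vertex} follows.
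\end{proof}

As in \cite{BGT}, Lemma~\ref{l.rematch} also shows that
\begin{equation}
\label{e.limits}
\text{the upper limits that define $f_0$ and $f(-1,\de_{(d,0,0)})$ are limits.}
\end{equation}
Indeed, let $e_N$ denote $\E \min H$ for either model on $N$ vertices. Rematching the edges between a set of $N$ vertices and a set of $N'$ vertices gives $e_{N+N'} \le e_N + e_{N'} + O((N+N')^{2/3})$. This implies the convergence of $e_N/N$, by the de Bruijn-Erd\H os extension of the subadditive lemma.

\section{A comparison principle}
\label{s.comp}

We now determine what can be obtained by using \eqref{e.vertex} repeatedly. For a measure $\nu$ on $\cT$, we define the transform
\begin{equation*}
\widehat \nu(z,u) := \sum_{\tau = (a,b,w)} \nu(\tau) \, z^a \, \overline z^{\, b} \, u^w \qquad \text{on} \quad \mathcal D := \{(z,u) \in \C^2 \ : \ |z| \le 1, \ |u| = 1\}.
\end{equation*}

\begin{proposition}[Comparison principle]
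\label{p.comp}
Let $\nu,\nu' \in \cM$ have the same total mass, with $\deg \nu = \deg \nu'$. If $\re \widehat{\nu'} \le \re \widehat \nu$ on $\mathcal D$, then $f(p,\nu') \le f(p,\nu)$ for every $p \in [-1,1]$.
\end{proposition}

The proof relies on two classical results. The first is Schoenberg's theorem \cite[Theorem~3.2.2]{BCR}: if a real symmetric kernel $K$ satisfies $\sum c_i c_j K(x_i,x_j) \le 0$ whenever $\sum c_i = 0$, then $e^{-\lambda K}$ is positive semidefinite for every $\lambda > 0$. The second is the theorem of Lindahl and Maserick \cite{LM}, see also \cite[Theorem~4.2.8]{BCR}. It concerns a bounded function $\psi$ on an abelian semigroup with neutral element and involution, such that the kernel $\psi(\tau_1 + \tau_2^*)$ is positive semidefinite. It states that $\psi$ is the integral, against a finite non-negative measure, of bounded functions $\rho$ satisfying $\rho(0) = 1$, $\rho(\tau_1 + \tau_2) = \rho(\tau_1)\rho(\tau_2)$ and $\rho(\tau^*) = \overline{\rho(\tau)}$. On $\cT$, these are the functions $(a,b,w) \mapsto z^a \, \overline z^{\, b} u^w$ with $(z,u) \in \mathcal D$.

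\begin{proof}[Proof of Proposition~\ref{p.comp}]
Replacing $\nu$ by $(\nu+\nu^*)/2$ changes $\widehat \nu$ into its real part, and does not change $f(p,\nu)$. We can thus assume that $\nu$ and $\nu'$ are invariant under $\tau \mapsto \tau^*$. Let $\mathcal K$ be the convex cone of finite sums $\sum_j \gamma_j * \gamma_j^*$, where each $\gamma_j$ is a signed measure of total mass zero. The elements of $\mathcal K$ have the same invariance.

\smallskip

\emph{Step 1.} We show that $\nu - \nu'$ belongs to the closure of $\mathcal K$ for the norm $\|\cdot\|$. If not, the Hahn-Banach theorem provides $\varphi : \cT \to \R$ with $|\varphi(a,b,w)| \le C(1+a+b+|w|)$, such that
\begin{equation}
\label{e.separate}
\int \varphi \, \mathrm d (\nu - \nu') > 0, \qquad \text{and} \qquad \int \varphi \, \mathrm d \kappa \le 0 \quad \text{for every } \kappa \in \mathcal K.
\end{equation}
By symmetrization, we can assume that $\varphi(\tau^*) = \varphi(\tau)$. Choosing $\kappa = \gamma * \gamma^*$ with $\gamma = \de_\tau - \de_0$ and $\tau = (a,b,w)$, and noticing that $\tau + \tau^*$ has zero weight, we find that
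\begin{equation*}
\varphi(\tau) \ge \tfrac 1 2 \big( \varphi(\tau + \tau^*) + \varphi(0) \big) \ge -C(1+a+b).
\end{equation*}
The function $1+a+b$ integrates to zero against $\nu-\nu'$ and against every element of $\mathcal K$. After adding a multiple of it to $\varphi$, we can therefore assume that $\varphi \ge 0$. By \eqref{e.separate}, Schoenberg's theorem applies to the kernel $\varphi(\tau_1 + \tau_2^*)$. For each $\lambda > 0$, we can then apply the Lindahl-Maserick theorem to the bounded function $e^{-\lambda \varphi}$, and obtain a non-negative measure $\mu_\lambda$ on $\mathcal D$ such that
\begin{equation*}
\int e^{-\lambda \varphi} \, \mathrm d (\nu-\nu') = \int_{\mathcal D} \big( \widehat \nu - \widehat{\nu'} \big) \, \mathrm d \mu_\lambda \ge 0.
\end{equation*}
The left side vanishes at $\lambda = 0$. Its derivative at this point is thus non-negative, which contradicts the first inequality in \eqref{e.separate}.

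\smallskip

\emph{Step 2.} If $\gamma$ has total mass zero, then $\gamma = \sqrt \lambda (\alpha_1 - \alpha_2)$ for some $\lambda \ge 0$ and probability measures $\alpha_1,\alpha_2$ with disjoint supports. By \eqref{e.vertex} and Lemma~\ref{l.basic}, for every $\mu \in \cM$,
\begin{equation}
\label{e.move}
\mu \ge |\gamma| * |\gamma|^* \quad \implies \quad f(p,\mu - \gamma * \gamma^*) \le f(p,\mu).
\end{equation}
Given $\ep > 0$, we use Step 1 to write $\nu - \nu' = \kappa + r$, with $\kappa = \sum_j \gamma_j * \gamma_j^* \in \mathcal K$ and $\|r\| \le \ep$. Let $\Gamma := \sum_j |\gamma_j| * |\gamma_j|^*$. For integers $0 \le i \le n$, we set
\begin{equation*}
\mu_i := \nu + |r| + \frac{2\Gamma}{n} - \frac i n \kappa = \Big(1-\frac i n\Big) \nu + \frac i n (\nu' + r) + |r| + \frac{2\Gamma}{n} \ge \frac{2\Gamma}{n}.
\end{equation*}
We go from $\mu_i$ to $\mu_{i+1}$ by subtracting the measures $n^{-1} \gamma_j * \gamma_j^*$ one at a time. All the intermediate measures are at least $\Gamma/n$, so \eqref{e.move} applies each time. Hence $f(p,\mu_n) \le f(p,\mu_0)$. We conclude using \eqref{e.lip}, by sending $n$ to infinity and then $\ep$ to zero.
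\end{proof}

The inequality between the transforms is allowed to fail by a multiple of $(\im z)^2$, if in exchange we increase $p$.

\begin{corollary}
\label{c.comp}
Let $\nu,\nu' \in \cM$ be probability measures supported on types of degree~$d$. If
\begin{equation*}
\re \widehat{\nu'}(z,u) \le \re \widehat \nu(z,u) + \frac d 2 (\im z)^2 \qquad \text{for every } (z,u) \in \mathcal D,
\end{equation*}
then $f(1,\nu') \le f(\frac 1 2, \nu)$.
\end{corollary}

\begin{proof}
Let $\zeta$ be the law of the type of a vertex of degree $2$ and weight $0$ with independent uniform signs. We have $\widehat \zeta = (\re z)^2$ and $\re \widehat \de_{(2,0,0)} = (\re z)^2 - (\im z)^2$. Proposition~\ref{p.comp} thus gives
\begin{equation}
\label{e.subdiv}
f\big(1, \nu' + \tfrac d 2 \de_{(2,0,0)}\big) \le f\big(1, \nu + \tfrac d 2 \zeta\big).
\end{equation}
In both models, the vertices of degree $2$ form paths between the other half-edges, together with cycles whose expected number is $o(N)$. After minimizing over its inner spins, a path acts as a single edge, whose sign is the product of the signs of the inner half-edges. By permutation invariance, contracting the paths yields a uniform matching of the other half-edges, in which the edges that were subdivided form a uniformly chosen subset. Half of all the half-edges belong to vertices of degree $2$, so this subset contains a proportion $\frac 1 2 + o(1)$ of the edges. The contracted paths have sign $+1$ on the left side of \eqref{e.subdiv}, and are scrambled on the right side. The two sides are therefore equal to $f(1,\nu')$ and $f(\frac 1 2,\nu)$.
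\end{proof}

\section{Descent to small magnetization}
\label{s.descent}

This section shows that a very small magnetization suffices to do better than the spin glass. From here on, $d$ is assumed to be larger than a suitable absolute constant, and we set
\begin{equation*}
k := d/2000.
\end{equation*}
We need a family of types that is nearly stable under convolution. For $D \in \N$, $\lambda \ge 0$ and $w \in \Z$, consider a vertex of degree $D$ and weight $w$, and a Poisson random variable $X$ of mean $\lambda$. We \emph{mark} $\min(X,D)$ of the half-edges and give them the sign~$+1$, while the others receive independent uniform signs. We denote the law of the resulting type by $\pi^D_{\lambda,w}$, and write $\pi_{\lambda,w} := \pi^d_{\lambda,w}$. In particular, $\pi_{0,0} = \pi_0$. We also set
\begin{equation*}
\iota := \de_{(0,0,1)}.
\end{equation*}
Adding $m \iota$ to a measure means adding $mN$ isolated spins of weight $1$, which can compensate for a magnetization of up to $mN$ in the last term of \eqref{e.def.H}.

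\begin{proposition}[Quadratic gain]
\label{p.descent}
For every $m \in \{2^{-j} : j \in \N\}$,
\begin{equation*}
f\big(\tfrac 1 2, \tfrac 1 4 \pi_{2k,1} + \tfrac 3 4 \pi_0 + \tfrac m 4 \iota\big) \le f_0 - \frac{m^2}{4} + 2 \cdot 12^{-d}.
\end{equation*}
\end{proposition}

\begin{proof}
For every $m > 0$, we define the gain
\begin{equation*}
g(m) := f_0 - f\big(\tfrac 1 2, \pi_{k,1} + m \iota\big).
\end{equation*}
The probability that a Poisson variable of mean $2k$ exceeds $d/2$ is at most $(4ek/d)^{d/2} \le 13^{-d}$. For probability measures $\mu,\mu'$ on types of degree $d$ and weight in $[-2,2]$, we write $\mu \approx \mu'$ if they can be coupled so as to differ with probability at most $13^{-d}$. By \eqref{e.lip}, replacing $\mu$ by $\mu'$ then changes $f$ by at most $2d(d+3) \, 13^{-d} \le 12^{-d}$.

\smallskip

\emph{Step 1.} We check that $g(1) \ge 1$. In the spin glass, Hoeffding's inequality shows that a given $\si$ violates fewer than $N(d/4 - \sqrt d/2)$ edges with probability at most $e^{-N}$. By a union bound, $f_0 \ge d/4 - \sqrt d/2$. In the model with parameters $(\frac 1 2, \pi_{k,1} + \iota)$, we give the spin $-1$ to the isolated vertices and the spin $+1$ to the others, so that the last term in \eqref{e.def.H} is $O(1)$. Let $s$ be the mean sign of a half-edge. This configuration violates a proportion $\frac 1 2(1- \frac{s^2}{2}) + o(1)$ of the $dN/2$ edges, and thus
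\begin{equation*}
g(1) \ge \frac{d s^2}{8} - \frac{\sqrt d}{2}.
\end{equation*}
This is at least $1$ for $d$ large, since $s$ tends to $1/2000$.

\smallskip

\emph{Step 2.} We dilute the system with a spin glass. The claim is that for $w \in \{1,2\}$ and $m > 0$,
\begin{equation}
\label{e.diluted}
f\big(\tfrac 1 2, \tfrac 1 4 \pi_{2k,w} + \tfrac 3 4 \pi_0 + \tfrac{wm}{4} \iota\big) \le f_0 - \tfrac 1 4 g(m) + 12^{-d}.
\end{equation}
By \eqref{e.dilute}, the left side is at most $\frac 1 4 f(\frac 1 8, \pi_{2k,w} + wm\iota) + \frac 3 4 f_0$. An edge sign of mean $\frac 1 8$ is the product of three independent signs of mean $\frac 1 2$. We leave one of them on the edge, and absorb the two others into the signs of its half-edges. This amounts to scrambling every half-edge independently with probability $\frac 1 2$, that is, to erasing each mark with probability $\frac 1 2$. The new law $\mu$ of the types satisfies $\mu \approx \pi_{k,w}$, and so
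\begin{equation*}
f\big(\tfrac 1 8, \pi_{2k,w} + wm\iota\big) \le f\big(\tfrac 1 2, \pi_{k,w} + wm\iota\big) + 12^{-d}.
\end{equation*}
In the model on the right side, let $S$ be the sum of the spins at the vertices of degree~$d$. After optimizing over the isolated spins, the last term in \eqref{e.def.H} is $dw(|S| - mN)_+ + O(1)$. Reversing a spin of the majority reduces $|S|$ by $2$ and violates at most $d$ new edges. For both values of $w$, the minimal energy is therefore within $O(1)$ of the least number of violated edges under the constraint $|S| \le mN$. Hence $f(\frac 1 2, \pi_{k,w} + wm\iota) = f_0 - g(m)$, and \eqref{e.diluted} follows.

\smallskip

\emph{Step 3.} We spread the marks back over all the vertices. Let $\alpha := \pi^{d/2}_{k,1}$ and $\alpha_0 := \pi^{d/2}_{0,0} = \alpha_0^*$. We have
\begin{equation*}
\alpha_0 * \alpha_0 = \pi_0, \qquad \alpha * \alpha_0 \approx \pi_{k,1}, \qquad \alpha * \alpha \approx \pi_{2k,2}, \qquad \alpha * \alpha^* \approx \pi_0.
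\end{equation*}
The second and third relations hold because no truncation occurs when the sum of the Poisson variables involved is at most $d/2$. For the last one, let $X$ and $X'$ be the two Poisson variables, and condition on the value of $X+X'$, assumed to be at most $d/2$. There are then $X$ marks of sign $+1$ and $X'$ marks of sign $-1$, and $X$ is binomial with parameters $X+X'$ and $\frac 1 2$. The total number of signs $+1$ is thus binomial with parameters $d$ and $\frac 1 2$, while the weights cancel.

We apply \eqref{e.vertex} with $\alpha_1 = \frac 1 2(\alpha + \alpha^*)$, $\alpha_2 = \alpha_0$, $\lambda = \frac 1 2$ and $\nu = \frac m 2 \iota$. Up to replacing some types by their mirror images, the measure $\alpha_1 * \alpha_2^*$ is $\alpha * \alpha_0 \approx \pi_{k,1}$, and the measure $\frac 1 2 \alpha_1 * \alpha_1^* + \frac 1 2 \alpha_2 * \alpha_2^*$ is
\begin{equation*}
\tfrac 1 4 \alpha * \alpha + \tfrac 1 4 \alpha * \alpha^* + \tfrac 1 2 \pi_0 \approx \tfrac 1 4 \pi_{2k,2} + \tfrac 3 4 \pi_0.
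\end{equation*}
We obtain that
\begin{equation*}
f\big(\tfrac 1 2, \pi_{k,1} + \tfrac m 2 \iota\big) \le f\big(\tfrac 1 2, \tfrac 1 4 \pi_{2k,2} + \tfrac 3 4 \pi_0 + \tfrac m 2 \iota\big) + 2 \cdot 12^{-d}.
\end{equation*}
Together with \eqref{e.diluted} for $w = 2$, this is the scaling inequality
\begin{equation}
\label{e.scaling}
g(m/2) \ge \tfrac 1 4 g(m) - 3 \cdot 12^{-d}.
\end{equation}

\emph{Step 4.} By Step 1, \eqref{e.scaling} and induction, we have $g(m) \ge m^2 - 4 \cdot 12^{-d}$ for every $m \in \{2^{-j} : j \in \N\}$. Inserting this into \eqref{e.diluted} for $w = 1$ completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{t.main}}
\label{s.proof}

Two tasks remain. We need to replace the isolated spins in Proposition~\ref{p.descent} by free spins of the graph itself, and then to return to the ferromagnet. The first task is the object of the next proposition. We set
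\begin{equation*}
m_* := \frac{8^{-d/2}}{4d^2}.
\end{equation*}

\begin{proposition}[Free spins restore the balance]
\label{p.free}
Let $\nu \in \cM$ have total mass $1-\frac 1 d$ and be supported on types of degree $d$. For every $m \in [0,m_*]$,
\begin{equation}
\label{e.free}
f\big(\tfrac 1 2, \nu + \tfrac 1 d \pi_{0,1}\big) \le f\big(\tfrac 1 2, \nu + \tfrac 1 d \pi_0 + m \iota\big).
\end{equation}
\end{proposition}

\begin{proof}
We start from the model on the right side of \eqref{e.free}. It contains a set $U$ of $\lfloor N/d \rfloor$ vertices of weight $0$, whose half-edges have independent uniform signs. We label the vertices by distinct integers, and call \emph{the ground state} the unique minimizer of the energy for which $\sum_v 2^{-v} \si_v$ is smallest. A vertex of $U$ is \emph{free} if it carries no loop and the ground state violates exactly $d/2$ of its edges.

\smallskip

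\emph{Step 1.} We show that, for $N$ large, each $v \in U$ is free with probability at least $8^{-d/2}$. We condition on the absence of a loop at $v$, an event of probability $1-o(1)$. We group the half-edges at $v$ into $d/2$ fixed pairs, delete $v$, and merge the two edges that correspond to each pair into a single edge. The sign of a merged edge is defined as the product of the signs of the two edges and of the two deleted half-edges. In this way, a merged edge is violated if and only if exactly one of the two original edges is violated, whatever the value of $\si_v$. Let $H^-$ be the energy of the new graph, and $\si^-$ its ground state. Since $v$ has weight $0$, we have $H(\si) \ge H^-(\si_{|V \setminus \{v\}})$ for every $\si$.

Suppose that $\si^-$ violates all the merged edges. Then both extensions of $\si^-$ to $V$ have energy $H^-(\si^-)$. They are thus minimizers of $H$, and every minimizer of $H$ restricts to a minimizer of $H^-$. As the quantity that breaks ties is a sum over the vertices, the ground state of $H$ is an extension of $\si^-$. It follows that $v$ is free.

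We now bound the probability of this event from below. In the new graph, the half-edges are matched uniformly, and the merged edges form a uniformly chosen set of $d/2$ edges. All edge signs are independent, with mean $0$ on the merged edges and mean $\frac 1 2$ elsewhere. Since $\frac 1 2 \ge \frac 2 3 \cdot \frac 3 4$, every event has at least $(2/3)^{d/2}$ times the probability it would have if all edge signs had mean $\frac 1 2$. Under this second law, the set of merged edges is uniform conditionally on the signed graph, and thus on $\si^-$. Moreover, given the matching and the signs of the half-edges, a fixed configuration violates the edges independently, each with probability at least $\frac 1 4$. By Hoeffding's inequality, it violates less than a fifth of them with probability at most $e^{-dN/400 + O(1)}$. There are $N+O(1)$ non-isolated vertices and $d \ge 400$, so by a union bound, $\si^-$ violates at least a fifth of the edges with probability $1-o(1)$. The probability that $v$ is free is therefore at least $(2/15)^{d/2} - o(1)$, uniformly in $v$. This proves the claim, since $\frac 2 {15} > \frac 1 8$.

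\smallskip

\emph{Step 2.} Write $c := 8^{-d/2}$. By Step 1, with probability at least $c/2$, there are at least $c|U|/2$ free vertices. On this event, we can select a set $I$ of pairwise non-adjacent free vertices such that
\begin{equation*}
|I| \ge \frac{c|U|}{2(d+1)} \ge m_* N.
\end{equation*}
Modifying the ground state $\si$ arbitrarily on $I$ does not change the number of violated edges.

We now delete the isolated vertices, and give to the vertices of $U$ new weights $(w_v)_{v \in U}$, chosen uniformly in $\{-1,1\}$ and independently of everything else. Let $H'$ be the new energy. The types in $U$ now have law $\frac 1 2 (\pi_{0,1} + \pi_{0,1}^*)$, so by Lemma~\ref{l.basic}, $H'$ describes the model on the left side of \eqref{e.free}. With probability $1-o(1)$, we have $|\sum_{v \in U \setminus I} w_v \si_v| \le N^{2/3}$. The sum of the deleted spins is at most $mN \le |I|$ in absolute value, so we can choose the spins on $I$ in such a way that $\sum_{v \in I} w_v \si_v$ is within $1$ of this sum. Hence, with probability at least $c/2 - o(1)$,
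\begin{equation*}
\min H' \le \min H + d \, (N^{2/3} + 1).
\end{equation*}
Since $c$ does not depend on $N$, and both minima satisfy \eqref{e.concentration}, we conclude that $\E \min H' \le \E \min H + o(N)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
We compare each of the ferromagnet and the spin glass with the model associated with
\begin{equation*}
\nu := \tfrac 1 4 \pi_{2k,1} + \tfrac 1 d \pi_{0,1} + \big(\tfrac 3 4 - \tfrac 1 d\big) \pi_0.
\end{equation*}

\emph{Step 1.} Let $m$ be the power of $2$ such that $2m_* < m \le 4m_*$. By Propositions~\ref{p.free} and~\ref{p.descent},
\begin{equation*}
f\big(\tfrac 1 2, \nu\big) \le f\big(\tfrac 1 2, \tfrac 1 4 \pi_{2k,1} + \tfrac 3 4 \pi_0 + \tfrac m 4 \iota\big) \le f_0 - m_*^2 + 2 \cdot 12^{-d}.
\end{equation*}
Since $m_*^2 = 8^{-d}/(16d^4)$, we have for $d$ large that
\begin{equation}
\label{e.gain}
f\big(\tfrac 1 2, \nu\big) \le f_0 - 2 \cdot 9^{-d}.
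\end{equation}

\emph{Step 2.} Let $X$ be the minimum of $d$ and a Poisson variable of mean $2k$, and let $t := \E[X]/d \le 2k/d$. We denote by $\nu'$ the law of the type of a vertex of degree $d$ and weight $1$ whose half-edges have independent signs of mean $t$. We show that
\begin{equation}
\label{e.convert}
f(1,\nu') \le f\big(\tfrac 1 2, \nu\big)
\end{equation}
by checking the assumption of Corollary~\ref{c.comp}. Fix $(z,u) \in \mathcal D$, and write $z = x+iy$. Let $Y$ be binomial with parameters $d$ and $t$, and set $c_j := z^j x^{d-j}$ for $0 \le j \le d$. We have
\begin{equation*}
\widehat \pi_0 = x^d, \qquad \widehat \pi_{0,1} = u x^d, \qquad \widehat \pi_{2k,1} = u \, \E [c_X], \qquad \widehat{\nu'} = u (x+ity)^d = u \, \E [c_Y].
\end{equation*}
The second differences of the sequence $(c_j)$ are $z^j x^{d-j-2} (z-x)^2$, and have modulus at most $y^2$. With $l := \lfloor dt \rfloor$, it follows that for every $j$,
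\begin{equation*}
|c_j - c_l - (j-l)(c_{l+1} - c_l)| \le \tfrac 1 2 (j-l)(j-l-1) \, y^2.
\end{equation*}
The variables $X$ and $Y$ have the same mean, which lies in $[l,l+1)$, and their variances are at most $2k$. Therefore
\begin{equation}
\label{e.est1}
\big| \widehat \pi_{2k,1} - \widehat{\nu'} \big| \le \tfrac 1 2 (\Var X + \Var Y) \, y^2 \le 2k y^2.
\end{equation}
Next, let $\omega$ be a square root of $u$, and set $A := \omega (x+ity)^{d/2}$ and $B := \omega x^{d/2}$. Since $|x+ity| \le 1$ and $dt/2 \le k$, we have $|A-B| \le k|y|$ and $|A|^2 - x^d \le k y^2$. Using that $\re (A^2) = |A|^2 - 2 (\im A)^2$, and similarly for $B$, we get
\begin{gather}
\label{e.est2}
x^d - \re \widehat{\nu'} = x^d - |A|^2 + 2 (\im A)^2 \ge 2 (\im A)^2 - k y^2, \\
\label{e.est3}
x^d (1 - \re u) = 2 (\im B)^2 \le 4 (\im A)^2 + 4 k^2 y^2.
\end{gather}
By \eqref{e.est1}, \eqref{e.est2} and \eqref{e.est3},
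\begin{align*}
\re \widehat \nu - \re \widehat{\nu'}
& = \frac 1 4 \re \big( \widehat \pi_{2k,1} - \widehat{\nu'} \big) + \frac 3 4 \big( x^d - \re \widehat{\nu'} \big) - \frac 1 d x^d (1-\re u) \\
& \ge \Big( \frac 3 2 - \frac 4 d \Big) (\im A)^2 - \Big( \frac{5k}{4} + \frac{4k^2}{d} \Big) y^2 \ge - \frac d 2 y^2.
\end{align*}
This proves \eqref{e.convert}.

\smallskip

\emph{Step 3.} Moving the signs of the half-edges onto the edges shows that $f(1,\nu') = f(t^2,\de_{(d,0,1)})$. By part (1) of Proposition~\ref{p.interp}, \eqref{e.convert} and \eqref{e.gain}, we obtain
\begin{equation*}
f(1,\de_{(d,0,1)}) \le f_0 - 2 \cdot 9^{-d} \qquad \text{and} \qquad f_0 \le f(-1,\de_{(d,0,0)}).
\end{equation*}
In view of \eqref{e.concentration} and \eqref{e.limits}, the two inequalities of Theorem~\ref{t.main} hold with probability tending to $1$ for the configuration model. The graph $G_N$ is distributed as this model conditioned to be simple. The probability of being simple stays bounded away from zero as $N$ tends to infinity, see \cite{Wor}, so the proof is complete.
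\end{proof}

\section{Heuristics and open questions}
\label{s.heur}

We close with a non-rigorous picture of the phenomenon, which is not used anywhere above.

\smallskip

Suppose that the cavity messages have a small mean $b$, and let $h$ be the Lagrange multiplier of the constraint on the magnetization. A spin then feels an average field $\kappa b + h$, with $\kappa$ of order $d$, and responds to it with a susceptibility $\chi$ of order $d^{-1/2}$. A proportion $m_0$ of the spins are free, and these respond fully to the sign of $h$, however small $h$ may be. This suggests that the gain over the spin glass, when a magnetization of at most $m$ is allowed, behaves like
\begin{equation*}
\sup_b \, \inf_h \Big( \frac \chi 2 (\kappa b + h)^2 + (m + m_0) |h| - \frac \kappa 2 b^2 \Big) = \frac 1 2 \big(\kappa - \chi^{-1}\big)_+ \, (m + m_0)^2.
\end{equation*}
The symmetric solution behind \eqref{e.ZB} is $b = h = 0$. For $m = 0$, it ceases to be optimal when $\kappa \chi > 1$ and $m_0 > 0$. Propositions~\ref{p.descent} and \ref{p.free} are the rigorous counterparts of these two conditions.

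\smallskip

The density of local fields in a mean-field spin glass is expected to vanish linearly at the origin, which would make $m_0$ of order $1/d$. We thus expect the true size of the gap in Theorem~\ref{t.main} to be of order $N/d$. The same picture suggests that \eqref{e.ZB} also fails for large odd $d$, with pairs of adjacent spins in the role of the free spins. Our proof does not cover this case, because a vertex of odd degree cannot be cut into two equal halves. Whether \eqref{e.ZB} holds for any $d \ge 3$ remains open.

\end{document}
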